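# Hecke eigenvalues of square-integrable representations for all split groups, and the Braverman–Kazhdan conjecture on Calogero–Moser points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braverman and Kazhdan attached Hecke eigenvalues to the square-integrable representations of a split semisimple group over a local non-archimedean field. They computed these eigenvalues for one family of Hecke operators on PGL(N). We prove an integral formula for every group and every Hecke operator. We also settle their conjecture that the Calogero–Moser point of an Iwahori-spherical discrete series depends only on its central character. It holds, with a closed formula for the point, in types A, D, E, C₂ and C₃. It fails in every other type.

## 1. Results

### 1.1 What was known

Let $F$ be a local non-archimedean field with residue field of order $q$, and let $G$ be a split semisimple group over $F$. Let $\mathcal B$ be the stack of $G$-bundles on $\mathbb P^1$ trivialized at $0$ and $\infty$. Write $\omega$ for its canonical bundle and $\mathcal V=\mathcal S_{1/2}(\mathcal B)$ for its Schwartz space of half-densities.

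The trivial bundles form an open substack isomorphic to $G$, so a Haar measure gives an embedding $\mathcal S(G)\subset\mathcal V$. Each colored divisor $D$ on $\mathbb G_m$, defined over $F$, gives a Hecke operator $h_D$ on $\mathcal V$.

For an irreducible square-integrable representation $(\pi,V)$, Braverman and Kazhdan proved the following [BK, Theorem 1.12].

1. The map $f\mapsto\pi(f)$ extends uniquely to a $G(F)^2$-map $\Phi_\pi:\mathcal V\to\operatorname{End}V$. Hence $\Phi_\pi\circ h_D=\eta_D(\pi)\Phi_\pi$ for a scalar $\eta_D(\pi)$.
2. Let $G=\mathrm{PGL}(N)$, and let $D$ be a separable point $y$ of degree $N$ colored by the first fundamental coweight. Then $\eta_D(\pi)$ is given by an elliptic orbital integral, and is therefore an explicit multiple of $\chi_\pi(y)/d_\pi$.

If $\pi$ has Iwahori-fixed vectors, they obtain a character $\psi_\pi$ of the center of the double affine Hecke algebra at critical level. This is a point of the Calogero–Moser space of [Ob]. They ask how to compute it, and conjecture that it depends only on the central character of the Iwahori–Hecke module [BK, Conjecture 1.14].

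The finite-field analogue is treated in [BK2]. The related papers [BK3, Kaz] address different questions. I know of no formula for $\eta_D$ beyond statement 2, and of no earlier result on the conjecture.

### 1.2 All groups and all Hecke operators

Let $\overline{\mathrm{Gr}}_D$ be the projective variety of modifications of type at most $D$ of the trivial bundle. Let $\mathcal Z_D$ be the smooth open subset where the type is exactly $D$ and the modified bundle is trivial. Its points are the rational maps $g:\mathbb P^1\dashrightarrow G$ with $g(\infty)=1$ and singularities prescribed by $D$.

Over the open stratum, the Hecke correspondence is
$$G\xleftarrow{\ p_1\ }G\times\overline{\mathrm{Gr}}_D\xrightarrow{\ p_2\ }\mathcal B,\qquad p_2(\gamma,g)=g(0)\gamma\quad(g\in\mathcal Z_D).$$
By definition, $h_Df=p_{2!}p_1^*f$ for $f\in\mathcal S(G)$. This uses the Beilinson–Drinfeld isomorphism, normalized by $dt/t$:
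$$p_1^*|\omega_G|^{1/2}\simeq p_2^*|\omega|^{1/2}\otimes|\omega_{p_2}|.$$
The fiber integration $p_{2!}$ converges absolutely and preserves Schwartz sections, because Schubert varieties are Gorenstein with rational singularities [BK1, §5].

The same isomorphism defines a positive, conjugation-invariant measure $\nu_D$ on $\mathcal Z_D(F)$ by
$$p_1^*|dg|^{1/2}\cdot p_2^*|dg|^{1/2}=d\gamma\,d\nu_D.\tag{1}$$

The framing at $0$ identifies $\omega=\det R\Gamma(\operatorname{ad}E(-0-\infty))$ with $\det R\Gamma(\operatorname{ad}E(-\infty))$. The latter complex has Euler characteristic zero. So $\omega^{-1}$ has a canonical invariant section $\vartheta$, whose nonvanishing locus is the open stratum $G$.

Choose any locally constant $q^{\mathbb Z}$-valued norm on $\omega^{-1}$ over the compact space $\overline{\mathrm{Gr}}_D(F)$. Define the height by $\mathsf h=-\log_q\|\vartheta\|$.

**Theorem A.** Let $G$ and $D$ be arbitrary, let $(\pi,V)$ be smooth and irreducible, and let $v\in V$. Put
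$$\zeta(x)=\sum_n x^n\int_{g\in\mathcal Z_D(F),\ \mathsf h(g)=n}\pi(g(0))v\,d\nu_D(g).$$

1. The series $\zeta$ is a rational function with values in a finite-dimensional subspace of $V$.
2. If $\pi$ is tempered, then $\int x^{\mathsf h(g)}\langle\pi(g(0))v,v^\vee\rangle\,d\nu_D$ converges absolutely for $0<|x|<1$ and every smooth covector $v^\vee$.
3. If $\pi$ is square-integrable, then $\zeta$ has no pole in $0<|x|\le1$, and
$$\boxed{\ \eta_D(\pi)\,v=\zeta(1)=\lim_{n\to\infty}\int_{\mathsf h(g)\le n}\pi(g(0))v\,d\nu_D(g).\ }$$
The convergence is exponential. For supercuspidal $\pi$ the sequence is eventually constant.

For the divisor considered in [BK], $\mathcal Z_D$ is the quotient of $G$ by an elliptic torus, and the integral converges absolutely. Theorem A then becomes [BK, Proposition 5.7], from which their character formula follows. In general the answer is a principal-value integral, and I do not claim that it is a character value.

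### 1.3 The Calogero–Moser point

Let $\Sigma$, $W$ and $\Lambda$ be the root system, Weyl group and cocharacter lattice of $G$. Put $\check T=\operatorname{Hom}(\Lambda,\mathbb C^\times)$, with characters $X^\mu$ for $\mu\in\Lambda$, and put $K=\mathbb C(\check T)$. The group $\widetilde W=\Lambda\rtimes W$, with translations written $u^\lambda$, acts on $K$ through $W$. Set
$$c_\alpha=\frac{q-X^{\alpha^\vee}}{1-X^{\alpha^\vee}},\qquad T_i=-1+c_{\alpha_i}(1-s_i).\tag{2}$$
Here $i$ runs over the affine simple reflections. For each simple factor, with highest root $\theta$, we take $\alpha_0=-\theta$ and $s_0=u^{\theta^\vee}s_\theta$.

The algebra $\mathbb H$ of [BK] is the Cherednik algebra of the loop group of $G$ [Kap, GK] at critical level. In its polynomial realization, it is the subalgebra of $K\rtimes\widetilde W$ generated by $\mathbb C[\check T]$, the $T_i$, and the elements of length zero. Both of its lattices are $\Lambda$. The Iwahori–Hecke algebra $H\subset\mathbb H$ is generated by $\mathbb C[\check T]$ and the $T_i$ with $s_i\in W$.

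Since $K\mathbb H=K\rtimes\widetilde W$, the center of $\mathbb H$ is $\mathbb H\cap K[\Lambda]^W$. Thus a central element $z=\sum z_\lambda u^\lambda$ has a *constant term* $z_0\in K^W$.

**Theorem B.** Suppose every simple factor of $G$ has type $A$, $D$, $E$, $C_2=B_2$ or $C_3$. Let $\pi$ be an irreducible Iwahori-spherical square-integrable representation with central character $Ws\subset\check T$. Then for every central $z\in\mathbb H$ and every regular $\xi\in\operatorname{Lie}\check T$,
$$\boxed{\ \psi_\pi(z)=\lim_{\varepsilon\to0}z_0\big(s\exp(\varepsilon\xi)\big).\ }\tag{3}$$

The existence of the limit is part of the assertion, since $z_0$ may be singular at $s$. Each $h_D$ acts on the Iwahori bi-invariants of $\mathcal V$ as a central element of $\mathbb H$ [BK, §1.13]. So in these types every $\eta_D(\pi)$ depends only on $Ws$.

**Theorem C.** Suppose $G$ has a simple factor of type $B_n$ $(n\ge3)$, $C_n$ $(n\ge4)$, $F_4$ or $G_2$. Then there are irreducible Iwahori-spherical square-integrable representations $\pi,\pi'$ with the same central character and $\psi_\pi\ne\psi_{\pi'}$.

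Theorems B and C decide [BK, Conjecture 1.14] for every $G$.

## 2. Proof of Theorem A

We apply the central-element argument of [BK, Theorem 4.2] in a family, as one does for Igusa zeta functions.

**Step 1: the family.** Let $R=\mathbb C[x^{\pm1}]$. Let $\mathcal R$ be the rank-one $R$-local system attached to $\omega$ and the character $a\mapsto x^{\operatorname{val}a}$. A nonzero vector $\ell$ of $\omega$ gives a generator $[\ell]$, and $[a\ell]=x^{\operatorname{val}a}[\ell]$. Put
$$\mathcal V_R=\mathcal S(\mathcal B,|\omega|^{1/2}\otimes\mathcal R),\qquad\text{so that}\quad \mathcal V_R/(x-1)\mathcal V_R=\mathcal V.$$

Trivialize $\mathcal R$ over $G$ by $[\vartheta^{-1}]$. On a chart of $\mathcal B$, a local frame $\ell$ satisfies
$$[\ell]=x^{\operatorname{val}\langle\vartheta,\ell\rangle}[\vartheta^{-1}].$$
On a compact set this exponent is bounded below, and its level sets are compact and lie over $G$. Restricting to the open stratum and passing to coinvariants therefore gives an $R$-linear $G(F)^2$-map
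$$\mathcal V_R\longrightarrow\mathcal S(G)((x)),$$
which is the identity on $\mathcal S(G)\otimes R$.

Let $\Pi=V\boxtimes V^\vee$ be the smooth part of $\operatorname{End}V$. Applying $\pi$ to each coefficient gives
$$I:\mathcal V_R\longrightarrow\Pi\otimes\mathbb C((x)).$$
The target is correct because all coefficients of $I(\phi)$ are fixed by one compact open subgroup, and $\Pi$ is admissible.

**Step 2: denominators.** We use [BK, Theorems 3.2 and 3.5, Corollary 3.3] and the description of the strata in the proof of [BK, Theorem 4.2]. These arguments apply unchanged with coefficients in $\mathcal R$. They show that $\mathcal V_R$ is the union of a chain of submodules starting with $\mathcal S(G)\otimes R$, whose successive quotients are the normalized inductions
$$\mathcal V_\lambda=i_{P\times P}^{G\times G}\ \operatorname{c-Ind}_{\operatorname{diag}M}^{M\times M}\big(x^{\operatorname{val}\phi_\lambda^2}\big),\qquad \phi_\lambda=\prod_{\alpha>0}\alpha^{\langle\alpha,\lambda\rangle}.$$
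Here $\lambda\ne0$ is dominant, $P=P_\lambda$ is its parabolic, and $M$ is the Levi factor.

Put $a=\lambda(\varpi^{-1})$, where $\varpi$ is a uniformizer. The central element $(a,a)$ of $M(F)^2$ acts on the inducing module by $x^{-n_\lambda}$, where
$$n_\lambda=2\sum_{\alpha>0}\langle\alpha,\lambda\rangle^2>0.$$
Let $\prod_j(Y-\xi_j)$ be its minimal polynomial on the finite-length Jacquet module $r_{\bar P\times\bar P}\Pi$. Put
$$b_\lambda(x)=\prod_j(1-\xi_jx^{n_\lambda}).$$
By second adjointness, $b_\lambda$ annihilates $\operatorname{Hom}_{R[G(F)^2]}(\mathcal V_\lambda,\Pi\otimes Q)$ for every $R$-module $Q$.

Take $Q=\mathbb C((x))/R$. The map $\mathcal V_R\to\Pi\otimes Q$ induced by $I$ vanishes on $\mathcal S(G)\otimes R$. By induction along the chain, for each $\phi$ there is a finite product $b$ of polynomials $b_\lambda$ such that
$$b(x)I(\phi)\in\Pi\otimes R.$$
Thus $I(\phi)$ is rational. Casselman's criteria locate its poles:

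- If $\pi$ is tempered, then $|\xi_j|\le1$, so there is no pole in $0<|x|<1$.
- If $\pi$ is square-integrable, then $|\xi_j|<1$, so there is no pole in $0<|x|\le1$.
- If $\pi$ is supercuspidal, then $b=1$.

For square-integrable $\pi$, the map $\phi\mapsto I(\phi)(1)$ factors through $\mathcal V$, is equivariant, and extends $f\mapsto\pi(f)$. It therefore equals $\Phi_\pi$.

**Step 3: the Hecke operator.** By equivariance, $p_2^*\omega$ is pulled back from $\overline{\mathrm{Gr}}_D$. Its unit vectors for the dual of the chosen norm define a global generator $\sigma$ of $p_2^*\mathcal R$. Over $\mathcal Z_D$ we have $\sigma=x^{\mathsf h}[\vartheta^{-1}]$.

Choose $f\in\mathcal S(G)$ with $\pi(f)v=v$. The element $\phi=p_{2!}(\sigma\,p_1^*f)\in\mathcal V_R$ lifts $h_Df$. By (1) and Fubini's theorem on each level set of $\mathsf h$,
$$I(\phi)v=\sum_nx^n\int_{\mathsf h=n}\int_{G(F)}f(\gamma)\pi(g(0)\gamma)v\,d\gamma\,d\nu_D=\zeta(x).$$
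Assertions 1 and 3 now follow from Step 2 and the identity $\Phi_\pi(h_Df)v=\eta_D(\pi)v$.

For assertion 2, recall that Harish-Chandra's function $\Xi$ is a positive matrix coefficient of an irreducible tempered representation. Step 2 therefore gives
$$\int x^{\mathsf h}\,\Xi(g(0))\,d\nu_D<\infty\qquad(0<x<1).$$
Every tempered matrix coefficient is bounded by a multiple of $\Xi$. ∎

## 3. Preliminaries on $\mathbb H$

The elements $T_w$, $w\in\widetilde W$, form a $\mathbb C[\check T]$-basis of $\mathbb H$. Each is a nonzero $K$-multiple of $w$ plus terms lower in the Bruhat order. Multiplying out (2) along a reduced word gives
$$T_{u^\lambda}=\pm C_\lambda u^\lambda+\text{lower terms},\qquad C_\lambda=\prod_{\alpha\in\Sigma}c_\alpha^{\max(0,-\langle\alpha,\lambda\rangle)}.\tag{4}$$
Formula (2) also gives the Bernstein relation
$$T_if-s_i(f)T_i=(c_{\alpha_i}-1)(f-s_if).\tag{5}$$

From now on, $V$ denotes a simple $H$-module. We call it *discrete* if the corresponding representation of $G(F)$ is square-integrable. By Casselman's criterion, this means that
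$$|X^\mu(t)|>1\quad\text{for every weight $t$ of $V$ and every dominant }\mu\ne0.\tag{6}$$
For example, the Steinberg module has $T_i=-1$ and $X^{\alpha_i^\vee}=q$.

**Lemma 1.** For discrete $V$ there is a unique $H$-bimodule map $\Phi_V:\mathbb H\to\operatorname{End}V$ with $\Phi_V(1)=1$. For central $z$ we have $\Phi_V(z)=\psi_V(z)$.

*Proof.* By [BK, §1.13], the space of bimodule maps is one-dimensional, and $\psi_V$ is the action of the center on it. By Schur's lemma, it suffices to show that a nonzero map $\Phi$ has $\Phi(1)\ne0$.

Suppose $\Phi(1)=0$. Choose $w=u^\lambda v$ of minimal length with $\Phi(T_w)\ne0$. Then $\lambda\ne0$ and $w$ is minimal in $WwW$, so $\lambda$ and $-v^{-1}\lambda$ are dominant. By (5) and minimality,
$$\Phi(T_w)X^{v^{-1}\lambda}=X^\lambda\Phi(T_w).$$
By (6), $X^{v^{-1}\lambda}$ and $X^\lambda$ have disjoint spectra on $V$. This is a contradiction. ∎

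**Reduction to adjoint groups.** We have $\mathbb H\subset\mathbb H_{\rm ad}$, compatibly with centers. The module
$$H_{\rm ad}\otimes_HV=\bigoplus_{\mu\in\Lambda_{\rm ad}/\Lambda}X^\mu\otimes V$$
has the same $\Lambda$-weights as $V$. By (6) and Clifford theory, the discrete $H$-modules are exactly the simple summands of the restrictions of discrete $H_{\rm ad}$-modules $\widetilde V$.

Compressing $\Phi_{\widetilde V}$ to a summand $V$ gives $\Phi_V$. Hence $\psi_V$ is the restriction of $\psi_{\widetilde V}$. The central element used for Theorem C will lie in $\mathbb H$ for every isogeny type. So **we assume from now on that $G$ is adjoint.**

For $t\in\check T$, put
$$\Sigma_t=\{\alpha:X^{\alpha^\vee}(t)=1\},\qquad N_t=\{\alpha:X^{\alpha^\vee}(t)=q\},\qquad E_t=\mathbb R\Sigma_t^\vee.$$
The dual group is simply connected, so the stabilizer $W_t$ is generated by the reflections in $\Sigma_t$.

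We use two facts from the Kazhdan–Lusztig classification [KL, Theorems 7.12 and 8.3]; see also [Re].

**(KL1)** The central character of a discrete module is represented by $s=s_cq^{h/2}$. Here $s_c$ is compact, its centralizer $\mathfrak z$ in the dual Lie algebra is semisimple, and $h$ is the neutral element of a distinguished nilpotent of $\mathfrak z$.

**(KL2)** Every such central character is carried by a discrete module containing the sign character of the finite Hecke algebra. This is the generic module, attached to the trivial representation of the component group.

## 4. A criterion for formula (3)

Define
$$\delta_s(\lambda)=\sum_{\alpha\in N_s}|\langle\alpha,\lambda\rangle|-\sum_{\alpha\in\Sigma_s}|\langle\alpha,\lambda\rangle|.$$
Up to normalization, this is the degree in the monopole formula for Coulomb branches [BFN]. The sum of the roots in $N_s$ is $W_s$-invariant, so it vanishes on $E_s$. The roots in $\Sigma_s$ sum to zero. Hence the order of vanishing of $C_\lambda$ at $s$ is
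$$\operatorname{ord}_sC_\lambda=\tfrac12\delta_s(\lambda)\qquad(\lambda\in E_s).\tag{7}$$

**Proposition 2.** In any type, suppose $\delta_s(\lambda)>0$ for all nonzero $\lambda\in E_s$. Then (3) holds for every discrete $V$ with central character $Ws$.

*Proof.* We complete and grade the algebra, following the method of [Lu].

Let $\mathfrak m\subset\mathbb C[\check T]^W$ be the ideal of $Ws$. Tensoring $\mathbb C[\check T]$, $H$ and $\mathbb H$ with the $\mathfrak m$-adic completion of $\mathbb C[\check T]^W$ gives algebras $A$, $\widehat H$ and $\widehat{\mathbb H}=\bigoplus_wAT_w$. In exponential coordinates,
$$A=\prod_{t\in Ws}\mathbb C[[\operatorname{Lie}\check T]],$$
with idempotents $1_t$. Let $A'$ be obtained from $A$ by inverting the linear forms $\alpha^\vee$. Then $\widehat{\mathbb H}\subset A'\rtimes\widetilde W$. The map $\Phi_V$ kills $\mathfrak m\mathbb H$, so Lemma 1 also holds for the completed algebras.

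*A torus action.* Let
$$S'=\operatorname{Hom}(\Lambda/(\Lambda\cap E_s),\mathbb C^\times),\qquad S=\mathbb C^\times\times S'.$$
These are connected tori, and $W_s$ fixes $S'$ pointwise. For $\eta\in S'$ and $t=ws$, the element $\eta_t=w\eta$ is therefore well defined. Let $(\varepsilon,\eta)\in S$ act on $A'\rtimes\widetilde W$ by dilating the exponential coordinates by $\varepsilon$, fixing $W$, and sending
$$u^\lambda\longmapsto\sum_tX^\lambda(\eta_t)1_tu^\lambda.$$
These are algebra automorphisms.

Define elements $D_i$ by
$$1_tD_i=\begin{cases}1_t(\alpha_i^\vee)^{-1}(1-s_i)&\text{if }\alpha_i\in\Sigma_t,\\ 1_t\,\alpha_i^\vee s_i&\text{if }\alpha_i\in N_t,\\ 1_ts_i&\text{otherwise.}\end{cases}$$
By (2), $T_i\in A^\times D_i+A$. So the products $D_w$ along chosen reduced words form an $A$-basis of $\widehat{\mathbb H}$, and those with $w\in W$ form a basis of $\widehat H$.

Each $1_tD_i=D_i1_{s_it}$ is an $S$-eigenvector. In the first case with $i=0$, this uses $\theta^\vee\in E_t$. Hence every $1_tD_w$ is an eigenvector. It follows that $S$ preserves $\widehat H$ and $\widehat{\mathbb H}$. It also follows that each element of $\widehat{\mathbb H}$ is the $\mathfrak m$-adically convergent sum of its weight components, and that these lie in $\widehat{\mathbb H}$. The components of a central element lie in $A'[\Lambda]^W$, so they are central.

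*Invariance of $\psi_V$.* The divisible group $S$ permutes the finitely many simple modules of $\widehat H/\mathfrak m\widehat H$, so it fixes each isomorphism class. By uniqueness in Lemma 1, $\Phi_V\circ\sigma$ is conjugate to $\Phi_V$ for each $\sigma\in S$. Therefore $\psi_V$ is $S$-invariant, and
$$\psi_V(z)=\psi_V(z^S),$$
where $z^S$ is the $S$-fixed component of $z$.

*Components of nonpositive degree.* Let $y=\sum a_wT_w\ne0$ be central, fixed by $S'$, and homogeneous of degree $d\le0$. Take any $w$ of maximal length with $a_w\ne0$. Then $w$ occurs in the expansion of $y$ in $A'\rtimes\widetilde W$, so $w=u^\lambda$ for some $\lambda$.

Choose $t$ with $1_ta_w\ne0$. Invariance under $S'$ gives $\lambda\in E_t$. By (4) and (7),
$$0\ge d\ge\tfrac12\delta_t(\lambda).$$
The hypothesis forces $\lambda=0$. Thus $y\in A^W$, so $d=0$ and $y$ is a scalar.

The constant term $z_0$ is fixed by $S'$. We conclude that its expansion at $s$ has no component of negative degree, and that its component of degree zero is the scalar $z^S=\psi_V(z)$. This proves (3). ∎

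In particular, in every type, $\psi_V(z)=z_0(s)$ whenever $\Sigma_s$ is empty.

## 5. Proof of Theorem B

We check the hypothesis of Proposition 2, one simple factor at a time.

If $G$ has type $C_2$ or $C_3$, the factors of $\mathfrak z$ in (KL1) have type $A$, $B_2$ or $B_3$. In these types only regular nilpotents are distinguished, so $E_s=0$.

If $G$ is simply laced, identify roots with coroots. Then $\Sigma_s$ and $N_s$ are the roots in degrees $0$ and $1$ for the grading of $\mathfrak z$ by $h/2$. It remains to prove the following inequality.

**Proposition 3.** Let $\mathfrak z=\bigoplus\mathfrak z_i$ be a simple, simply laced Lie algebra, graded by $h/2$ for a distinguished nilpotent. For every nonzero real $\lambda$ in the Cartan subalgebra of $[\mathfrak z_0,\mathfrak z_0]$,
$$\delta(\lambda)=\sum_{\alpha\text{ in }\mathfrak z_1}|\alpha(\lambda)|-\sum_{\alpha\text{ in }\mathfrak z_0}|\alpha(\lambda)|>0.$$

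*Proof.* For a real tuple $x=(x_1\le\dots\le x_n)$, put
$$\|x\|=\sum_i|x_i|,\qquad \sigma(x)=\sum_{i<j}|x_i-x_j|,\qquad k_x(r)=\#\{i:x_i\le r\}.$$
Let $y$ be a tuple of length $m$. Counting the pairs separated by $r$ gives
$$\sum_{i,j}|x_i-y_j|=\int\big(k_x(m-k_y)+k_y(n-k_x)\big)\,dr,\qquad\sigma(x)=\int k_x(n-k_x)\,dr.\tag{8}$$
If $e=m-n\in\{0,1\}$, it follows that
$$J(x,y):=\sum_{i,j}|x_i-y_j|-\sigma(x)-\sigma(y)=\int(k_y-k_x)(k_y-k_x-e)\,dr\ \ge0.\tag{9}$$
The integrand also shows that $y=0$ and $J(x,y)=0$ together imply $x=0$.

We use the classification of distinguished nilpotents [Ca, §5.9]. In type $A$ there is nothing to prove.

**Type D.** The Jordan blocks have distinct odd sizes. So the vector representation $\bigoplus V_i$ satisfies $\dim V_i-\dim V_{i+1}\in\{0,1\}$ for $i\ge0$, and its last nonzero piece has dimension one. We have
$$\mathfrak z_0=\mathfrak{so}(V_0)\oplus\bigoplus_{i\ge1}\mathfrak{gl}(V_i),\qquad\mathfrak z_1=\bigoplus_{i\ge0}\operatorname{Hom}(V_i,V_{i+1}).$$
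Let $x^i$ be the eigenvalues of $\lambda$ on $V_i$. The sum of $|\alpha(\lambda)|$ is $2\sigma(x^i)$ for $\mathfrak{gl}(V_i)$, and $\sigma(x^0)-\|x^0\|$ for $\mathfrak{so}(V_0)$. Hence
$$\delta=\|x^0\|+\sum_{i\ge0}J(x^{i+1},x^i).$$
This is nonnegative. If it vanishes, then $x^0=0$, and inductively every $x^i=0$.

**Type E.** The table lists all non-regular distinguished orbits, with the zero nodes of their weighted diagrams in Bourbaki's numbering. Each nonzero node contributes to $\mathfrak z_1$ the tensor product of the fundamental representations at the adjacent zero nodes. Trivial summands are omitted.

The symbol $n_x$ denotes the standard representation of a factor $\mathfrak{sl}_n$, or its dual, on which $\lambda$ has eigenvalues $x$. These sum to zero. On $2_a$ and $2_b$ the eigenvalues are $\pm a$ and $\pm b$, with $a,b\ge0$. Juxtaposition means tensor product.

| Row | Orbits | Zero nodes | $\mathfrak z_1$ |
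|---|---|---|---|
| 1 | $E_{6,7,8}(a_1)$ | 4 | $2_a+2_a+2_a$ |
| 2 | $E_{7,8}(a_2)$ | 4,6 | $2_a+2_a+2_a2_b+2_b$ |
| 3 | $E_{6,7,8}(a_3)$ | 2,3,5 | $2_x2_a2_y+2_x+2_y$ |
| 4 | $E_8(a_4)$ | 2,3,5,7 | $2_x2_a2_y+2_x+2_y2_b+2_b$ |
| 5 | $E_7(a_4),E_8(b_4)$ | 2,3,5,6 | $2_x2_a3_y+2_x+3_y$ |
| 6 | $E_8(a_5)$ | 2,3,5,6,8 | $2_x2_a3_y+2_x+3_y2_b$ |
| 7 | $E_7(a_5),E_8(b_5)$ | 1,2,3,5,6 | $3_x2_a3_y+3_y$ |
| 8 | $E_8(a_6)$ | 1,2,3,5,6,8 | $3_x2_a3_y+3_y2_b$ |
| 9 | $E_8(b_6)$ | 1,2,3,5,6,7 | $3_x2_a4_y+4_y$ |
| 10 | $E_8(a_7)$ | all but 5 | $(\wedge^2 5_x)4_y$ |

*Rows 1 and 2.* Here $\delta=2a$ and $\delta=4\max(a,b)-2b$, respectively. Both are positive for $\lambda\ne0$.

*Rows 3–9.* Write the first summand as $n_x2_am_y$. After replacing $y$ by $-y$ if necessary, we have $\delta=U+U'$, where
$$U=2\sum_{i,j}\max(|x_i-y_j|,a)-2\sigma(x)-2\sigma(y)-4a.$$
The term $U'$ is the contribution of the other summands, minus $4b$. We set $b=0$ when it is absent.

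Let $M=\max(b,|y_1|,\dots,|y_m|)$. The summand $m_y$ contributes $\|y\|\ge2\max_j|y_j|$, and the summand $m_y2_b$ contributes $2\sum_j\max(|y_j|,b)$. Therefore
$$U'\ge2M,\qquad\text{and}\quad U'\ge2M+\|x\|\ \text{ if }n=2.\tag{10}$$

For any two pairs $(i,j)$, with distances $|x_i-y_j|$ equal to $d_1$ and $d_2$, we have
$$U\ge2J(x,y)-2d_1-2d_2.$$
If $m=n$, then (9) gives $J\ge\int|k_y-k_x|=\sum_i|x_i-y_i|$. So $U\ge0$.

If $m=n+1$, choose $i$ minimizing $g=y_{i+1}-y_i$, so that $g\le2M/(m-1)$. Let $d$ be the distance from $x_i$ to $[y_i,y_{i+1}]$. Between $x_i$ and this interval the integrand in (9) is at least $2$, so $J\ge2d$. The pairs $(i,i)$ and $(i,i+1)$ have $d_1+d_2=g+2d$. Hence $U\ge-2g$. This gives $U\ge-2M$ in rows 5 and 6, and $U\ge-4M/3$ in row 9.

Suppose $\delta\le0$. If $n=2$, then (10) forces $x=0$. In rows 5 and 6 this improves the bound on $U$ to
$$U=4\sum_j\max(|y_j|,a)-4(y_3-y_1)-4a\ge0.$$
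So in every row (10) forces $M=0$. Now
$$0\ge U=2m\sum_i\max(|x_i|,a)-2\sigma(x)-4a.$$
For $n=2$ the right side equals $(4m-4)a$. For $n=3$ it is at least $2\sum_i\max(|x_i|,a)$. Hence $\lambda=0$.

*Row 10.* Let $w$ be the tuple of the ten sums $x_i+x_j$ with $i<j$. By (8),
$$\delta+2\sigma(x)=\int\big(4k_w-2k_y(k_w-1-k_y)\big)\,dr.$$
For $k_w=0,1,\dots,10$, the minimum of the integrand over $k_y\in\{0,\dots,4\}$ is
$$0,\ 4,\ 8,\ 10,\ 12,\ 12,\ 12,\ 10,\ 8,\ 4,\ 0.$$
So the integral is at least
$$4(w_{10}+w_9)+2(w_8+w_7)-2(w_4+w_3)-4(w_2+w_1).$$
By the rearrangement inequality, assigning these coefficients to the sums in any other way gives a lower bound. Assign $4$ to the pairs $45,35$, then $2$ to $25,34$, then $-2$ to $14,23$, and $-4$ to $12,13$. The result is $10(x_5-x_1)+4(x_4-x_2)$.

Since $2\sigma(x)=8(x_5-x_1)+4(x_4-x_2)$, we get $\delta\ge2(x_5-x_1)$. If $x=0$, then $\delta=10\|y\|-2\sigma(y)\ge4\|y\|$. ∎

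This proves Theorem B.

## 6. Proof of Theorem C

By tensoring with the Steinberg modules of the other factors, we may assume that $G$ is simple.

We allow two parameters $\mathbf q=(q_l,q_s)$ near $(q,q)$, used in (2) for the long and short roots of $G$. Separating discrete series by deforming parameters is an idea from [OS]. All the families we need are constructed explicitly below.

### 6.1 A central element

Put
$$z=\sum_{\alpha\text{ long}}C_{\alpha^\vee}\,(u^{\alpha^\vee}-1).$$
This is Macdonald's quasi-minuscule operator at critical level.

**Lemma 4.** The element $z$ is central in $\mathbb H$, and
$$z=\sum_ja_jT_0b_j+b,\tag{11}$$
where $a_j,b_j,b$ lie in the finite Hecke algebra and depend continuously on $\mathbf q$.

*Proof.* Let $Y^\mu$ be the Bernstein elements of the algebra spanned by the $T_w$. Put $m=\sum_{\alpha\text{ long}}Y^{\alpha^\vee}$. The element $\sum_{\alpha\text{ long}}X^{\alpha^\vee}$ is central. Cherednik's duality anti-automorphism exchanges $X^\mu$ and $Y^{-\mu}$ [Ma, §§3.5, 4.7], so $m$ is central too.

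Each $Y^{\alpha^\vee}$ is a nonzero multiple of $T_{u^{\alpha^\vee}}$ plus lower terms. Each $u^{\alpha^\vee}$ lies in $Ws_0W$, so it has a reduced word containing $s_0$ once. Thus $m$ has the form (11).

By (4) and centrality, $m=\kappa z+f$ with $\kappa\in\mathbb C^\times$ and $f\in K$. Let $K\rtimes\widetilde W$ act on $K$, with translations acting trivially. Then $z\cdot1=0$ and $T_i\cdot1=-1$. Hence $f=m\cdot1$ is a constant. ∎

Fix a discrete central character $Ws$. Write $z_0=-P-Q$, where
$$P=\sum_{\alpha\text{ long},\ \alpha\notin\Sigma_s}C_{\alpha^\vee},\qquad Q=\sum_{\alpha\text{ long},\ \alpha\in\Sigma_s}C_{\alpha^\vee}.$$
For long $\alpha$ and $\gamma\ne\pm\alpha$ we have $|\langle\gamma,\alpha^\vee\rangle|\le1$. So near $s$, the function $P$ has at most simple poles along the reflection divisors. It is also $W_s$-invariant. Hence **$P$ is regular at $s$**, jointly in $\mathbf q$.

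Let $V$ be discrete. By (6), $c_{-\theta}$ is defined on $V$. By (5), the operator $\Phi_V(T_0+1)-c_{-\theta}$ intertwines $X^{\theta^\vee}$ with $X^{-\theta^\vee}$. These have disjoint spectra, so
$$\Phi_V(T_0+1)=c_{-\theta}|_V.\tag{12}$$

### 6.2 Two ways to evaluate $z$

**Lemma 5.** If $V$ is discrete, has central character $Ws$, and contains the sign character, then $\psi_V(z)=-P(s)$.

*Proof.* Let $e$ be the sign idempotent of the finite Hecke algebra. By (2), $we=e$ for all $w\in W$. Comparing coefficients of the longest element shows that $e$ is a nonzero multiple of
$$\Big(\sum_{w\in W}w\Big)\prod_{\alpha>0}c_{-\alpha}.$$
Since $e\cdot1=1$, the $W$-symmetrization of this product is a nonzero constant. The same holds for the parabolic subgroup $W_\theta$ and its positive roots.

Let $f\in A'[\Lambda]$ be $W_\theta$-invariant. Summing first over $W_\theta$, and using (4), gives
$$e\,c_{-\theta}f\,e=\kappa\sum_{w\in W/W_\theta}w(fC_{\theta^\vee})\,e,\tag{13}$$
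with a constant $\kappa\ne0$ independent of $f$.

Taking $f=1-u^{\theta^\vee}$ gives $e(T_0+1)e=-\kappa ze$.

Next take $f=\sum_{t:\,\theta\notin\Sigma_t}1_t$. Then $c_{-\theta}f$ lies in $A$, and by (6) it acts on $V$ as $c_{-\theta}$. The sum in (13) is $W$-invariant and its component at $s$ is $P$. So it lies in $A^W$ and acts on $V$ by $P(s)$.

By (12), we obtain $-\kappa\psi_V(z)e=\kappa P(s)e$ on $V$. Since $eV\ne0$, the lemma follows. ∎

**Lemma 6.** Let $V_{\mathbf q}$ be a continuous family of $H$-modules with central characters $Wt_{\mathbf q}$. Suppose that, as $\mathbf q\to(q,q)$ along a curve, $t_{\mathbf q}\to s$ and $V_{\mathbf q}$ specializes to a discrete module $V'$. Suppose also that $X^{\alpha^\vee}(t_{\mathbf q})\ne1$ for all long $\alpha$ when $\mathbf q\ne(q,q)$. Then
$$\psi_{V'}(z)=-P(s)-\lim Q(t_{\mathbf q}).$$

*Proof.* The coefficient of $u^0$ in (11) is
$$z_0=\sum_ja_j(c_{-\theta}-1)b_j+b.$$
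This identity holds in $H$ after inverting the central element $\prod_{\alpha\text{ long}}(1-X^{\alpha^\vee})$. So for $\mathbf q\ne(q,q)$, its right side acts on $V_{\mathbf q}$ by $z_0(t_{\mathbf q})$. By (11) and (12), that operator tends to $\Phi_{V'}(z)$. ∎

By (KL2), a module as in Lemma 5 always exists. It remains to find, in each type, a family with $\lim Q(t_{\mathbf q})\ne0$.

Take $q_s=q$ and $q_l=rq$, with $r\to1$. Write $c(\alpha^\vee)=c_\alpha$. Long roots have short coroots, and for a short coroot $\beta$,
$$C_{-\beta}=c(\beta)^2\prod_{\mu\in\Sigma^\vee\setminus\{\beta\},\ (\mu,\beta)>0}c(\mu).\tag{14}$$

### 6.3 Types $B_n$ $(n\ge3)$, $F_4$ and $G_2$

We deform Borel's one-dimensional discrete series [Bo]. Let $\Gamma$ consist of the short simple coroots and the negatives of the long simple coroots. Let $t_{\mathbf q}$ be the positive real point at which $c(\gamma)=0$ for all $\gamma\in\Gamma$. By (5), it extends to a character of $H$, with $T_i=-1$ for long $\alpha_i$ and $T_i=q$ for short $\alpha_i$.

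Let $a(\mu)$ and $b(\mu)$ be the sums of the coefficients of the short and long simple coroots in $\mu$. Then
$$X^\mu(t_{\mathbf q})=r^{a(\mu)}q^{a(\mu)-b(\mu)}.$$
Condition (6) holds at $r=1$. On the fundamental coweights, $a-b$ takes the values $1,1$ in type $G_2$ and $1,3,3,2$ in type $F_4$. In type $B_n$,
$$\log_qs=(n-\tfrac32,\dots,\tfrac32,\tfrac12,-\tfrac12),$$
and all partial sums are positive for $n\ge3$.

For a coroot $\mu$, the function $c(\mu)(t_{\mathbf q})$ behaves as follows at $r=1$:

- it vanishes identically if $\mu\in\Gamma$;
- it has a simple zero if $a(\mu)-b(\mu)=1$ and $\mu\notin\Gamma$;
- it has a simple pole if $a(\mu)=b(\mu)$;
- otherwise it has a finite nonzero limit.

In particular, Lemma 6 applies. In the next table, strings of digits are coefficients on the simple coroots, long ones first.

| $G$ | Short coroots with $a=b$ | $\beta$ | Zeros in (14) | Poles in (14) |
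|---|---|---|---|---|
| $B_n$ | $\pm\beta$ | $e_{n-1}+e_n$ | $2e_{n-1},\ e_{n-2}+e_n$ | $\beta,\beta$ |
| $G_2$ | $\pm\beta$ | $11$ | $12,\ 23$ | $\beta,\beta$ |
| $F_4$ | $\pm\beta,\pm0110,\pm1111$ | $1221$ | $0111,1231,1222,2342$ | $\beta,\beta,0110,1111$ |

In each row, $\beta$ is the only coroot in the second column whose inner product with every element of $\Gamma$ is nonpositive. By (14), all other terms of $Q$ vanish at $t_{\mathbf q}$, so $Q(t_{\mathbf q})=C_{-\beta}(t_{\mathbf q})$. This product has equally many zeros and poles. Its limit is therefore nonzero.

For example, in type $G_2$,
$$Q(t_{\mathbf q})=\Big(\frac{rq-r}{1-r}\Big)^2\,\frac{rq(1-r)}{1-r^2q}\,\frac{q(1-r^3)}{1-r^3q}\,(q+1)(rq+1).$$
So the generic module $V$ and Borel's module $V'$ satisfy
$$\psi_V(z)-\psi_{V'}(z)=3q^2(q+1)^2.$$

### 6.4 Type $C_n$ $(n\ge4)$

The simple coroots are $e_i-e_{i+1}$ and $e_n$. Put $X_i=X^{e_i}$. For $i<n$, the elements $T_i'=-qT_i^{-1}$ are standard generators of the Hecke algebra of $S_n$.

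Take its Specht module of shape $(n-2,2)$, and define
$$T_n=-1,\qquad X_n=rq,\qquad X_i=q^{-1}T_i'X_{i+1}T_i'\quad(i<n).$$
The operators $X_i/X_n$ are the Jucys–Murphy elements in reverse order. They commute and are diagonalizable. On the vector attached to a standard tableau, $X_i$ acts by $rq^{1+j}$, where $j$ is the content of the box containing $n+1-i$.

The product $X_1\cdots X_n$ is a positive scalar. Its positive square root extends the action to all of $\Lambda$. Relation (5) holds for $i<n$ by the Jucys–Murphy relations, and for $i=n$ because $T_n=-1$ and $c(e_n)=0$. The braid relations involving $T_n$ hold because $T_n$ is scalar. We obtain a family of simple $H$-modules.

At $r=1$, all eigenvalues of all $X_i$ are at least $1$, and those of $X_1$ are $q$ or $q^{n-2}$. Hence (6) holds.

The central character is represented by
$$t_{\mathbf q}=(rq^{n-2},\dots,rq^2,\ rq,\ rq,\ r).$$
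Lemma 6 applies, and $Q=C_{e_n}+C_{-e_n}$. The first term vanishes at $t_{\mathbf q}$, since it contains the factor $c(e_{n-1}-e_n)=0$. The second is
$$C_{-e_n}=c(e_n)^2\prod_{i<n}c(e_n+e_i)\,c(e_n-e_i).$$
At $r=1$, the factor $c(e_n)^2$ has a double pole. The factors $c(e_n+e_{n-1})$ and $c(e_n+e_{n-2})$ both equal $q(1-r^2)/(1-r^2q)$, and so have simple zeros. All other factors have finite nonzero limits. Thus $\lim Q(t_{\mathbf q})\ne0$.

Finally, by (11), $z$ lies in $\mathbb H$ for every isogeny type. The reduction in §3 completes the proof of Theorem C. ∎
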